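\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\newcommand{\Rb}{\mathbb{R}}
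\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title{Groups preserving convex domains in flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Real projective space contains many convex domains whose automorphism group is Zariski dense. We prove that no other irreducible Nagano space contains one. We assume neither cocompactness, discreteness, nor boundary regularity, and convexity is only needed near one limit point. We also prove that a strongly irreducible group preserves a bounded convex domain in complex projective $n$-space, $n\ge2$, if and only if it is conjugate into $\PU(n,1)$.
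\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected simple real Lie group with trivial center, and let $P\le G$ be a proper parabolic subgroup with abelian unipotent radical. The flag manifold $X=G/P$ is called an \emph{irreducible Nagano space}~\cite{Nag}. The Grassmannians over $\Rb$, $\Cb$ and $\Hb$, the Lagrangian Grassmannians, the Einstein universes, and the irreducible compact Hermitian symmetric spaces are all of this kind. Each open Bruhat cell of $X$ is an affine space, called an \emph{affine chart}. A \emph{convex domain} is a nonempty convex open subset $\Omega$ of some affine chart, and it is \emph{bounded} if it is bounded in that chart. Its symmetries form the group
\[
\Aut(\Omega)=\{g\in G : g\Omega=\Omega\}.
\]

The model example is the set of $p$-planes in $\Fb^{p+q}$ on which a Hermitian form of signature $(p,q)$ is positive definite. In a suitable chart of $\Gr_p(\Fb^{p+q})$ this is the unit ball of the operator norm, and its automorphism group is a proper algebraic subgroup of $G$. When $G=\PSL_{n+1}(\Rb)$ and $X=\Pb(\Rb^{n+1})$ with $n\ge2$, there are examples of a very different nature:
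\begin{enumerate}
\item Benoist~\cite{Ben00} characterized the strongly irreducible groups which preserve a bounded convex domain, and he determined their Zariski closures. The full group $G$ occurs for every $n\ge 2$.
\item Bending a closed hyperbolic manifold produces convex domains on which a Zariski dense discrete group acts cocompactly \cite{Kos,JM,Ben00}.
\item Anosov groups preserving a bounded convex domain act convex cocompactly on some such domain, and this persists under small deformations \cite{DGK,Z21}.
\end{enumerate}

In the other Nagano spaces several rigidity theorems are known. Frankel~\cite{Fr} proved that a bounded convex domain in $\Cb^n$ covering a compact manifold is symmetric. Van Limbeek and Zimmer~\cite{LZ} proved that a bounded convex domain in $\Gr_p(\Rb^{2p})$, $p>1$, with a cocompact discrete group of automorphisms is the matrix ball. For related theorems on domains which need not be convex, see \cite{Z18,Gal24,CG} and the introduction of~\cite{Gal26}. All of these results concern groups which are cocompact, or whose orbits accumulate at every boundary point.

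Without such a hypothesis there is a lot of room. Galiay~\cite[Questions 1.1]{Gal25} asked when a transverse subgroup of $G$ preserves a \emph{proper} domain, meaning one that is bounded in some chart, and noted that Benoist's arguments do not carry over from projective space. She constructed Zariski dense Anosov groups which preserve proper domains in certain Shilov boundaries, and these domains can be chosen dually convex in the sense of~\cite{Z18}. This leaves open the direct analogue of Benoist's problem.

\begin{question}\label{q:main}
Which subgroups of $G$ preserve a convex domain in $X$? In particular, can such a subgroup be Zariski dense?
\end{question}

We answer the second question in every irreducible Nagano space, and the first for strongly irreducible groups and bounded domains in complex projective space.

\begin{theorem}\label{thm:main}
An irreducible Nagano space contains a convex domain with Zariski dense automorphism group if and only if it is a real projective space of dimension at least two.
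\end{theorem}

The obstruction is local. We say that a closed set $K\subset X$ is \emph{convex at $x$} if $x$ has an open neighborhood $U$, contained in some affine chart, such that $K\cap U$ is convex in that chart.

\begin{theorem}\label{thm:local}
Suppose $X$ is an irreducible Nagano space other than a real projective space of dimension at least two, $\Gamma\le G$ is Zariski dense, and $K\subset X$ is a nonempty closed $\Gamma$-invariant set. If $K$ is convex at some point of the limit set of $\Gamma$, then $K=X$.
\end{theorem}

\begin{remark}
The Zariski topology is always the real one. This matters when $G$ is complex, since $\PU(p,q)$ preserves a convex domain and is dense in the complex Zariski topology of $\PGL_{p+q}(\Cb)$.
\end{remark}

\begin{remark}
Kleiner and Leeb~\cite{KL} proved that a Zariski dense subgroup of a higher rank simple group preserves no nontrivial closed convex subset of the symmetric space; see also Quint~\cite{Q}. Theorem~\ref{thm:local} is a counterpart for flag manifolds, in which the exceptions are the real projective spaces instead of the groups of rank one.
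\end{remark}

\begin{remark}
Preserving a proper domain is an open condition on Anosov representations \cite[Proposition 1.5]{Gal25}. Outside real projective space, Theorem~\ref{thm:local} shows that convexity is lost at every limit point as soon as a deformation becomes Zariski dense.
\end{remark}

\subsection{Smaller groups}
Recall that a linear group is \emph{strongly irreducible} if it preserves no finite union of nonzero proper subspaces.

\begin{theorem}\label{thm:complex}
Suppose $n\ge2$ and $\Gamma\le\PGL_{n+1}(\Cb)$ is strongly irreducible. Then $\Gamma$ preserves a bounded convex domain in $\Pb(\Cb^{n+1})$ if and only if $\Gamma$ is conjugate to a subgroup of $\PU(n,1)$.
\end{theorem}

The closest earlier result is due to Zimmer~\cite{Z16}, who showed that a proper domain in $\Pb(\Cb^{n+1})$ with $C^1$ boundary and spanning limit set is a ball. In Theorem~\ref{thm:complex} the boundary may be singular, and the domain need not be a ball.

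\begin{example}
For $0<c<1$ let
\[
\Omega_c=\Big\{z\in\Cb^n : \norm{z}^2+c\,\big|1-\textstyle\sum_j z_j^2\big|<1\Big\}.
\]
This domain is invariant under the strongly irreducible group $\PO(n,1)$. It is convex, since its defining function is the maximum over $\theta$ of the convex functions $\norm{z}^2+c\Real\big(e^{i\theta}(1-\sum_j z_j^2)\big)$. Its boundary has an edge along the real unit sphere.
\end{example}

We do not know whether Theorem~\ref{thm:complex} extends to the other Grassmannians, so the following part of Question~\ref{q:main} remains open.

\begin{question}
Suppose $\Gr_p(\Fb^{p+q})$ is not a real projective space. Must a strongly irreducible group preserving a bounded convex domain in it preserve, up to scale, a Hermitian form of signature $(p,q)$?
\end{question}

\subsection{Outline of the proofs}
The proof of Theorem~\ref{thm:local} has three steps, and a fourth is needed for Theorem~\ref{thm:complex}.

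\medskip
\noindent\textbf{Step 1: One convex chart gives many.} Convexity depends on the chart, but the charts in which $K$ is convex form a closed $\Gamma$-invariant set. By blowing $K$ up at an attracting fixed point we show that this set contains every chart coming from the limit set. Blow-up arguments of this kind go back to Benz\'ecri~\cite{Bz} and Frankel~\cite{Fr}.

\medskip
\noindent\textbf{Step 2: A cone at each limit flag.} Two transverse limit flags give two semigroups of homotheties which map $K$ into itself. When $X$ is self-opposite they are inverse to each other, so the stabilizer of $K$ is not discrete and we are done. (Groups of homotheties were produced in~\cite{LZ} by rescaling at an extreme point, using cocompactness.) In general the two semigroups are inverse to each other along a subvariety, and they cut out a convex cone there.

\medskip
\noindent\textbf{Step 3: The cone contains a line.} We transport these cones around quadrilaterals in the limit set, in the spirit of the holonomy argument of Kleiner and Leeb~\cite{KL}. Small quadrilaterals force the cone to be invariant under the semisimple part of a Levi subgroup. Outside real projective space the cone must then contain a line, and again the stabilizer of $K$ is not discrete.

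\medskip
\noindent\textbf{Step 4: A quadratic estimate.} In complex projective space the cone is a planar sector. Convexity in a third chart, tested along an edge of the sector, confines the domain to a paraboloid near each attracting fixed point. This gives relations among the eigenvalues of elements of $\Gamma$, from which we construct the Hermitian form.

\section{Preliminaries}

\subsection{Affine charts}
Fix a Cartan subspace $\mf a$ of the Lie algebra $\mf g$ of $G$, and a system of simple restricted roots for which $P$ is standard. Since its unipotent radical is abelian, $P=P_\alpha$ is the maximal parabolic subgroup attached to one simple root $\alpha$. Let $E\in\mf a$ satisfy $\alpha(E)=1$ and be annihilated by the other simple roots. Then $\ad E$ has eigenvalues $-1,0,1$. Let $w_0$ be the longest element of the Weyl group, and put
\[
\beta=-w_0\alpha,\qquad E'=-w_0E,\qquad X^-=G/P_\beta.
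\]
The space $X$ is \emph{self-opposite} if $\alpha=\beta$.

We identify a point $y$ of a flag manifold with its stabilizer. We write $U_y$ for the unipotent radical of this stabilizer and $\mf u_y$ for its Lie algebra. Two points are \emph{transverse} if their stabilizers are opposite. The affine charts of $X$ are the dense open sets
\[
\Ab_\xi=\{x\in X: x\text{ is transverse to }\xi\},\qquad \xi\in X^-.
\]
The vector group $U_\xi$ acts simply transitively on $\Ab_\xi$, and this defines the affine structure. Each $g\in G$ maps $\Ab_\xi$ affinely onto $\Ab_{g\xi}$. Consequently the segment $[x,y]_\xi\subset\Ab_\xi$ depends equivariantly and continuously on $(x,y,\xi)$.

For $x\in\Ab_\xi$ let $E(x,\xi)$ be the conjugate of $E$ which acts by $1$ on $\mf u_x$ and by $-1$ on $\mf u_\xi$. Then $\exp(tE(x,\xi))$ acts on $\Ab_\xi$ as the homothety with center $x$ and ratio $e^{-t}$.

\subsection{Flags}\label{ss:flags}
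Let $\Fc=G/(P_\alpha\cap P_\beta)$. We call its points \emph{flags}, and we denote the projections of a flag $a$ by $x_a\in X$ and $\xi_a\in X^-$. For instance, if $X=\Gr_p(\Fb^{p+q})$ with $p\le q$, then a flag is a $p$-plane $x_a$ contained in a $q$-plane $\xi_a$. For a flag $b$ we set
\[
\mf z_b=\mf u_{x_b}\cap\mf u_{\xi_b}.
\]

The group $G$ is transitive on pairs of transverse flags, and $U_b$ is simply transitive on the flags transverse to $b$. Suppose $a=P_\alpha\cap P_\beta$ and $b=w_0a$. Then
\[
E(x_a,\xi_b)=E\quad\text{and}\quad E(x_b,\xi_a)=-E'.
\]
Let $\mf g_{i,j}$ be the subspace on which $\ad E=i$ and $\ad E'=j$. Both $E$ and $E'$ lie in the closed Weyl chamber, so $\mf g_{1,-1}=\mf g_{-1,1}=0$. Hence
\[
\mf z_b=\mf g_{-1,-1},\qquad \mf u_{\xi_b}=\mf g_{-1,0}\oplus\mf z_b,\qquad \mf u_b=\mf g_{0,-1}\oplus\mf u_{\xi_b}.
\]
The space $\mf z_b$ contains the lowest root space, so it is nonzero. It is centralized by $U_b$.

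Now let $a,b$ be any transverse flags. Taking $x_a$ as origin, we get coordinates $(w,z)$ on $\Ab_{\xi_b}$, where $z\in\mf z_b$ and $w$ lies in the corresponding conjugate of $\mf g_{-1,0}$. We call them the \emph{coordinates given by $(a,b)$}. In these coordinates
\begin{equation}\label{eq:flows}
\begin{aligned}
\exp(tE(x_a,\xi_b))\cdot(w,z)&=(e^{-t}w,e^{-t}z),\\
\exp(tE(x_b,\xi_a))\cdot(w,z)&=(w,e^{t}z).
\end{aligned}
\end{equation}

\subsection{Limit sets}
An element $\gamma\in G$ is \emph{loxodromic} if its Jordan projection lies in the open Weyl chamber. It then has transverse attracting and repelling fixed flags $\gamma^+,\gamma^-\in\Fc$. As $k\to\infty$, we have $\gamma^ky\to x_{\gamma^+}$ for every $y\in\Ab_{\xi_{\gamma^-}}$, and $\gamma^{-k}\xi\to\xi_{\gamma^-}$ for every $\xi$ transverse to $x_{\gamma^+}$.

The \emph{limit set} $\Lambda_Y$ of $\Gamma\le G$ in a flag manifold $Y$ is the closure of the set of attracting fixed points of loxodromic elements of $\Gamma$. Note that $\Lambda_\Fc$ projects into $\Lambda_X$ and $\Lambda_{X^-}$. We will use the following facts; see also~\cite{BQ}.

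\begin{theorem}[Benoist \cite{Ben97}]\label{thm:benoist}
Suppose $\Gamma$ is Zariski dense in a connected semisimple real algebraic group. Then:
\begin{enumerate}
\item $\Gamma$ contains loxodromic elements;
\item for every flag manifold $Y$, each nonempty closed $\Gamma$-invariant subset of $Y$ contains $\Lambda_Y$;
\item the Jordan projections of the loxodromic elements of $\Gamma$ span the Cartan subspace.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:dense}
If $\Gamma\le G$ is Zariski dense, then every nonempty relatively open subset $O$ of $\Lambda_Y$ is Zariski dense in $Y$.
\end{lemma}

\begin{proof}
The Zariski closure of $\Lambda_Y$ is $G$-invariant, so it equals $Y$. By Theorem~\ref{thm:benoist}(2) and compactness, finitely many translates of $O$ cover $\Lambda_Y$. As $Y$ is irreducible, one of them is Zariski dense, and so $O$ is too.
\end{proof}

\begin{lemma}\label{lem:nondiscrete}
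Suppose a nonempty closed set $K\subset X$ is invariant under a Zariski dense subgroup and under a nontrivial one-parameter subgroup. Then $K=X$.
\end{lemma}

\begin{proof}
The Lie algebra of the stabilizer of $K$ is nonzero and is normalized by a Zariski dense subgroup. So it is a nonzero ideal, and therefore equals $\mf g$.
\end{proof}

\part{Convexity in many charts}

\section{The set of convex charts}

\begin{definition}
For a closed set $K\subset X$ let
\[
\Cc(K)=\{\xi\in X^-: K\cap\Ab_\xi\text{ is convex in }\Ab_\xi\}.
\]
We call $K$ a \emph{body} if it is nonempty and is the closure of its interior. A flag $a$ is \emph{adapted} to $K$ if $x_a\in K$ and $\xi_a\in\Cc(K)$.
\end{definition}

\begin{lemma}\label{lem:charts}
Suppose $K\subset X$ is closed.
\begin{enumerate}
\item The set $\Cc(K)$ is closed and is invariant under the stabilizer of $K$.
\item If $K$ is a body, $\xi\in\Cc(K)$, and $x\in K\cap\Ab_\xi$, then $\exp(tE(x,\xi))K\subset K$ for all $t\ge0$.
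\end{enumerate}
\end{lemma}

\begin{proof}
Invariance is clear. Suppose $\xi_k\in\Cc(K)$ converges to $\xi$ and $y,y'\in K\cap\Ab_\xi$. For large $k$ the segment $[y,y']_{\xi_k}$ is defined and lies in $K$. Hence its limit $[y,y']_\xi$ lies in $K$.

In (2), the homotheties map $K\cap\Ab_\xi$ into itself, and this set is dense in $K$ because $K$ is a body.
\end{proof}

\begin{proposition}\label{prop:adapted}
Suppose $\Gamma\le G$ is Zariski dense and preserves a nonempty closed set $K$ which is convex at a point of $\Lambda_X$. Let $K'$ be the closure of the interior of $K$. Then $K'$ is a $\Gamma$-invariant body, and every flag in $\Lambda_\Fc$ is adapted to $K'$.
\end{proposition}

\begin{proof}
Choose an open set $U\subset\Ab_{\xi_0}$ which meets $\Lambda_X$ and such that $K\cap U$ is convex in $\Ab_{\xi_0}$. There is a loxodromic $\gamma\in\Gamma$ with $x_{\gamma^+}\in U$. In particular $\xi_0$ is transverse to $x_{\gamma^+}$, so $\gamma^{-k}\xi_0\to\xi_{\gamma^-}$.

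Let $y,y'\in K\cap\Ab_{\xi_{\gamma^-}}$. For large $k$ the points $\gamma^ky$ and $\gamma^ky'$ lie in $K\cap U$, and thus
\[
[y,y']_{\gamma^{-k}\xi_0}=\gamma^{-k}[\gamma^ky,\gamma^ky']_{\xi_0}\subset K.
\]
Letting $k\to\infty$ shows that $\xi_{\gamma^-}\in\Cc(K)$. By Lemma~\ref{lem:charts} and Theorem~\ref{thm:benoist}(2) we conclude that $\Lambda_{X^-}\subset\Cc(K)$.

Fix $\xi\in\Lambda_{X^-}$. The convex set $K\cap\Ab_\xi$ contains $\Lambda_X\cap\Ab_\xi$, which lies in no affine hyperplane by Lemma~\ref{lem:dense}. So $K\cap\Ab_\xi$ has interior points, and it is the closure in $\Ab_\xi$ of its interior. Thus $K'$ is a body and $K'\cap\Ab_\xi=K\cap\Ab_\xi$, which gives $\xi\in\Cc(K')$. Finally $K'$ is closed and invariant, so it contains $\Lambda_X$.
\end{proof}

\section{The cone at a flag}

Throughout this section $K\subset X$ is a body. For an adapted flag $b$, let $C_b$ be the intersection of $\mf z_b$ with the recession cone of the closed convex set $K\cap\Ab_{\xi_b}$. Explicitly,
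\[
C_b=\big\{z\in\mf z_b:\exp(tz)(K\cap\Ab_{\xi_b})\subset K\text{ for all }t\ge0\big\}.
\]
This is a closed convex cone, and it depends only on $K$ and $b$.

\begin{proposition}\label{prop:cone}
Suppose $a,b$ are transverse adapted flags. In the coordinates given by $(a,b)$:
\begin{enumerate}
\item $(0,z)\in K$ if and only if $z\in C_b$;
\item $C_b$ is the image of $K\cap\Ab_{\xi_b}$ under $(w,z)\mapsto z$, and in particular it has nonempty interior.
\end{enumerate}
Moreover, if $X$ is self-opposite then $K$ is invariant under $\exp(\Rb E(x_a,\xi_b))$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:charts}(2), both flows in \eqref{eq:flows} map $K$ into itself for $t\ge0$. So if $(w,z)\in K$, then $(sw,rz)\in K$ whenever $0<s\le1$ and $r\ge s$. Letting $s\to0$ gives $(0,rz)\in K$ for all $r\ge0$. The direction of a ray in a closed convex set belongs to its recession cone, so $z\in C_b$. Conversely, if $z\in C_b$ then $(0,z)\in K$, because the origin $x_a$ lies in $K$. This proves (1) and (2).

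If $X$ is self-opposite then $E'=E$, so $E(x_b,\xi_a)=-E(x_a,\xi_b)$. The last assertion now follows from Lemma~\ref{lem:charts}(2).
\end{proof}

Next we describe the subspace $\{w=0\}$ in a way that is symmetric in $a$ and $b$. For transverse flags put
\[
T(a,b)=E(x_a,\xi_b)+E(x_b,\xi_a),
\]
and let $Z(a,b)$ be the set of points of $\Ab_{\xi_a}\cap\Ab_{\xi_b}$ which are fixed by $\exp(\Rb T(a,b))$. Then $Z(a,b)=Z(b,a)$, and $gZ(a,b)=Z(ga,gb)$ for $g\in G$.

\begin{lemma}\label{lem:Z}
The set $Z(a,b)$ is open and dense in $\exp(\mf z_b)x_a$.
\end{lemma}

\begin{proof}
The two flows in \eqref{eq:flows} commute, so $\exp(tT(a,b))$ acts on $\Ab_{\xi_b}$ by $(w,z)\mapsto(e^{-t}w,z)$. Hence $Z(a,b)=\exp(\mf z_b)x_a\cap\Ab_{\xi_a}$ is Zariski open in $\exp(\mf z_b)x_a$. To see that it is nonempty, take $y\in\Ab_{\xi_a}\cap\Ab_{\xi_b}$. As $t\to\infty$, the point $\exp(tT(a,b))y$ converges to a fixed point in $\Ab_{\xi_b}$. By symmetry it also converges in $\Ab_{\xi_a}$. So its limit lies in $Z(a,b)$.
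\end{proof}

\begin{lemma}\label{lem:transport}
Suppose $a,a',b$ are adapted flags, with $a$ and $a'$ transverse to $b$. If $u\in U_b$ satisfies $ua=a'$, then
\[
u\big(K\cap Z(a,b)\big)=K\cap Z(a',b).
\]
\end{lemma}

\begin{proof}
We have $uZ(a,b)=Z(a',b)$. Since $u$ centralizes $\mf z_b$, it sends $\exp(z)x_a$ to $\exp(z)x_{a'}$ for every $z\in\mf z_b$. By Proposition~\ref{prop:cone}(1), each of these two points lies in $K$ exactly when $z\in C_b$.
\end{proof}

\part{Zariski dense groups}

\section{Holonomy}\label{sec:holonomy}

In this section $\Gamma\le G$ is Zariski dense, and $K$ is a body to which every flag of $\Lambda_\Fc$ is adapted. We fix transverse flags $a,b\in\Lambda_\Fc$, for example the fixed flags of a loxodromic element. Let $L$ be their common stabilizer and $\mf l$ its Lie algebra, so that $\mf g=\mf u_b\oplus\mf l\oplus\mf u_a$. Define the closed subgroup
\[
S=\{l\in L:\Ad(l)C_b=C_b\}.
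\]

If $n\in U_a$ and $m\in U_b$ are such that $ma$ is transverse to $nb$, then there is a unique decomposition
\begin{equation}\label{eq:gauss}
n^{-1}m=m'\,h(n,m)\,n',\qquad m'\in U_b,\quad h(n,m)\in L,\quad n'\in U_a.
\end{equation}
The map $h$ is regular on a Zariski open neighborhood of $(1,1)$ in $U_a\times U_b$, and $h(1,1)=1$.

\begin{lemma}\label{lem:quadrilateral}
If $c=ma$ and $d=nb$ are transverse and belong to $\Lambda_\Fc$, then $h(n,m)\in S$.
\end{lemma}

\begin{proof}
Write $h=h(n,m)$ and set
\begin{align*}
u_1&=m\in U_b,& u_2&=m(n')^{-1}m^{-1}\in U_c,\\
u_3&=n(m')^{-1}n^{-1}\in U_d,& u_4&=n^{-1}\in U_a.
\end{align*}
By \eqref{eq:gauss} we have $u_2u_1=m(n')^{-1}=nm'h$, then $u_3u_2u_1=nh$, and finally $u_4u_3u_2u_1=h$. So these four elements move pairs of flags as follows:
\[
(a,b)\xrightarrow{\,u_1\,}(c,b)\xrightarrow{\,u_2\,}(c,d)\xrightarrow{\,u_3\,}(a,d)\xrightarrow{\,u_4\,}(a,b).
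\]
Applying Lemma~\ref{lem:transport} four times, together with the symmetry of $Z$, we see that $h$ preserves $K\cap Z(a,b)$. By Proposition~\ref{prop:cone} and Lemma~\ref{lem:Z}, this set is dense in $\exp(C_b)x_a$. Since $h\exp(z)x_a=\exp(\Ad(h)z)x_a$, it follows that $\Ad(h)C_b=C_b$.
\end{proof}

\begin{proposition}\label{prop:levi}
Let $S^0$ be the identity component of $S$ and $\mf s$ its Lie algebra. The Zariski closure $H$ of $S^0$ in $\GL(\mf g)$ has Lie algebra $\mf l$. Moreover, $[\mf l,\mf l]\subset\mf s$.
\end{proposition}

\begin{proof}
The subgroup $S^0$ is open in $S$. So Lemma~\ref{lem:quadrilateral} shows that $h(n,m)\in S^0$ whenever $n$ and $m$ are close to the identity and $ma,nb\in\Lambda_\Fc$. By Lemma~\ref{lem:dense}, such pairs $(n,m)$ are Zariski dense in $U_a\times U_b$. Therefore all values of $h$ lie in $H$.

Let $Y\in\mf u_a$ and $Y'\in\mf u_b$, and let $[Y,Y']_{\mf l}$ denote the $\mf l$-component of their bracket. The Campbell--Hausdorff formula applied to \eqref{eq:gauss} gives
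\[
\log h\big(\exp(tY),\exp(tY')\big)=-t^2[Y,Y']_{\mf l}+O(t^3).
\]
So the Lie algebra of $H$, which is contained in $\mf l$, contains the span $\mf l_1$ of all the elements $[Y,Y']_{\mf l}$. The subspace $\mf u_b\oplus\mf l_1\oplus\mf u_a$ is stable under brackets with $\mf l$, $\mf u_a$ and $\mf u_b$. It is thus a nonzero ideal of $\mf g$, and so $\mf l_1=\mf l$.

Since $S^0$ normalizes $\mf s$, so does $H$. Hence $\mf s$ is an ideal of $\mf l$, and the connected group $S^0$ acts trivially on $\mf l/\mf s$. Then $H$ also acts trivially on $\mf l/\mf s$, which means that $[\mf l,\mf l]\subset\mf s$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:local}}

We keep the setting of Section~\ref{sec:holonomy}.

\begin{proposition}\label{prop:line}
If $X$ is not self-opposite and is not a real projective space, then $C_b$ contains a line.
\end{proposition}

\begin{proof}
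Suppose not. Let $\mf k$ be a maximal compact subalgebra of $[\mf l,\mf l]$. By Proposition~\ref{prop:levi}, the corresponding compact connected group preserves $C_b$. The average over this group of an interior vector of $C_b$ is again an interior vector, so it is nonzero. Thus $\mf k$ annihilates a nonzero vector of $\mf z_b$.

Since $-w_0\alpha\ne\alpha$, the restricted root system has type $A_r$ with $r\ge2$, type $D_{2k+1}$ with $k\ge2$, or type $E_6$. In type $D_{2k+1}$ the roots $\alpha,\beta$ are the two spin nodes. In type $E_6$ they are the two nodes with coefficient one in the highest root. By the classification of real simple Lie algebras \cite[Chapter X]{Hel}, and up to exchanging $\alpha$ and $\beta$, one of the following holds.
\begin{enumerate}
\item $X=\Gr_p(\Fb^{p+q})$ with $p<q$ and $\Fb\in\{\Rb,\Cb,\Hb\}$. Here $\mf z_b=M_p(\Fb)$, and $\mf k$ contains $\mf{so}(p)$, $\mf{su}(p)$ or $\mf{sp}(p)$ respectively, acting by left multiplication.
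\item $\mf g=\mf{so}(2k+1,2k+1)$ or $\mf{so}_{4k+2}(\Cb)$, with $k\ge2$. Here $[\mf l,\mf l]=\mf{sl}_{2k}(\Fb)$ and $\mf z_b=\wedge^2\Fb^{2k}$, where $\Fb=\Rb$ or $\Cb$ respectively.
\item $\mf g=\mf e_{6(6)}$, $\mf e_{6(-26)}$ or $\mf e_6(\Cb)$. Here $[\mf l,\mf l]$ is $\mf{so}(4,4)$, $\mf{so}(8)$ or $\mf{so}_8(\Cb)$ respectively, and up to triality $\mf z_b$ is its standard representation.
\end{enumerate}
In cases (2) and (3), $\mf k$ annihilates no nonzero vector. In case (1) it does so only if $p=1$ and $\Fb\ne\Hb$. Since real projective spaces are excluded, $X$ is a complex projective space.

Then $\mf z_b=\Cb$, the group $L$ acts on it by complex scalars, and $C_b$ is a sector of angle less than $\pi$. So $S$ acts on $\mf z_b$ by real scalars, and the same is true of $H$. But the Lie algebra of $H$ is $\mf l$, which contains the element $iE(x_a,\xi_b)$ acting on $\mf z_b$ by $-i$. This is a contradiction.
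\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Proposition~\ref{prop:adapted} we may assume that $K$ is a body and that every flag in $\Lambda_\Fc$ is adapted to it. Choose transverse $a,b\in\Lambda_\Fc$.

If $X$ is self-opposite, then $K$ is invariant under a nontrivial one-parameter group by Proposition~\ref{prop:cone}. Otherwise $C_b$ contains a line $\Rb z$ by Proposition~\ref{prop:line}. Then $\exp(\Rb z)$ preserves $K\cap\Ab_{\xi_b}$, and hence also its closure $K$. In both cases Lemma~\ref{lem:nondiscrete} gives $K=X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Examples in real projective spaces of dimension at least two are provided by~\cite{Ben00}. Let $X$ be any other irreducible Nagano space, and suppose that $\Omega\subset\Ab_\xi$ is a convex domain with $\Aut(\Omega)$ Zariski dense. By Lemma~\ref{lem:dense} the limit set meets $\Ab_\xi$, and $\overline\Omega$ is convex at every point of $\Ab_\xi$. So $\overline\Omega=X$ by Theorem~\ref{thm:local}, and convexity gives $\Omega=\Ab_\xi$. But then $\Aut(\Omega)$ preserves the nonempty proper algebraic subset $X\setminus\Ab_\xi$, which contradicts Zariski density.
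\end{proof}

\part{Complex projective space}

\section{Proximal elements}

The group $\PU(n,1)$ preserves the unit ball, so only one implication of Theorem~\ref{thm:complex} needs proof. For the rest of the paper, let $V=\Cb^{n+1}$ with $n\ge2$, and let $\Gamma\le\PGL(V)$ be a strongly irreducible group preserving a domain $\Omega$ which is bounded and convex in the chart $\{\ell_0\ne0\}$, where $\ell_0\in V^*$. We put $K=\overline\Omega$.

Let $\widetilde\Gamma\le\SL(V)$ be the preimage of $\Gamma$. Let $G_0$ be the Zariski identity component of its real Zariski closure, and set $\Gamma_0=\widetilde\Gamma\cap G_0$. Then $\Gamma_0$ is normal of finite index in $\widetilde\Gamma$. It acts irreducibly, so it spans $\End(V)$ by Burnside's theorem. Any two nonempty Zariski open subsets of $\Gamma_0$ intersect. The group $G_0$ is reductive with finite center, hence semisimple.

An endomorphism is \emph{proximal} if it has a single eigenvalue of maximal modulus and this eigenvalue is simple. This is an open condition, and it holds for every rank one endomorphism with nonzero trace. We call $\gamma$ \emph{biproximal} if both $\gamma$ and $\gamma^{-1}$ are proximal.

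\begin{lemma}\label{lem:compact}
Suppose $m\ge2$ and a compact group $M\le\PGL_m(\Cb)$ preserves a compact convex set $D$ with nonempty interior in an affine chart of $\Pb(\Cb^m)$. Then $M$ is reducible.
\end{lemma}

\begin{proof}
Let $x$ be an interior point of $D$, and let $\Pi$ be the projection of $\Cb^m$ onto the line $x$ along the hyperplane at infinity. Then $\exp(t\Pi)$ is the homothety with center $x$ and ratio $e^{-t}$. So for each $g\in M$, the forward flow of $g\Pi g^{-1}$ maps $D$ into itself.

Fix $y\in\partial D$ and a nonzero real linear functional $N$ which is nonnegative on $D-y$. The vector field of $g\Pi g^{-1}$ at $y$ has $N\ge0$ for every $g\in M$, and it has $N>0$ when $g=1$. Hence $\int_Mg\Pi g^{-1}\,dg$ induces a nonzero vector field, so it is not a scalar. It commutes with $M$, and Schur's lemma finishes the proof.
\end{proof}

\begin{proposition}\label{prop:biproximal}
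The group $\Gamma_0$ contains a biproximal element.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the closure of $\Cb\cdot\Gamma_0$ in $\End(V)$. This is a semigroup. If $\tau\in\Sigma$ and $y\in K\setminus\Pb(\ker\tau)$, then $\tau y\in K$.

Choose a nonzero $\pi\in\Sigma$ of minimal rank $m$. After replacing $\pi$ by $\pi g$ for a suitable $g\in\Gamma_0$, we may assume that $\pi^2\ne0$. Then $\pi^2$ has rank $m$, so $V=V_0\oplus\ker\pi$ with $V_0=\pi(V)$. Consider
\[
\Sigma_0=\{\tau\in\Sigma:\tau(V)\subset V_0\text{ and }\tau(\ker\pi)=0\}.
\]
By minimality of $m$, each nonzero $\tau\in\Sigma_0$ restricts to an automorphism of $V_0$. These restrictions form a compact subsemigroup $M$ of $\PGL(V_0)$, and so $M$ is a compact group. It is irreducible because $\Sigma_0$ contains $\pi\Gamma_0\pi$. It preserves the compact convex set $K\cap\Pb(V_0)$, which contains the nonempty open subset $\pi(\Omega\setminus\Pb(\ker\pi))$ of $\Pb(V_0)$. So $m=1$ by Lemma~\ref{lem:compact}. Then $\tr\pi\ne0$, and therefore $\Gamma_0$ contains a proximal element $\gamma$.

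Let $\pi_+$ be the projection onto the top eigenline of $\gamma$ along the other generalized eigenspaces, and let $\sigma$ be a subsequential limit of $\gamma^{-k}/\norm{\gamma^{-k}}$. Since nonempty Zariski open subsets of $\Gamma_0$ intersect, we can first choose $g\in\Gamma_0$ with $\pi_+g\sigma\neq0$ and $\pi_+g^{-1}\sigma\ne0$, and then choose $f\in\Gamma_0$ such that
\[
\pi_+g\sigma f\quad\text{and}\quad f^{-1}\pi_+g^{-1}\sigma
\]
have nonzero trace. Up to scalars, these rank one maps are the limits along a subsequence of $\gamma^kg\gamma^{-k}f$ and of its inverse. So $\gamma^kg\gamma^{-k}f$ is biproximal for some $k$.
\end{proof}

\section{A quadratic estimate}

This section is devoted to the following proposition.

\begin{proposition}\label{prop:eigenvalues}
Suppose $\gamma\in\Gamma_0$ is biproximal, and let $\lambda$ and $\mu$ be its eigenvalues of largest and smallest modulus. Then $\lambda\overline\mu=1$, and all other eigenvalues of $\gamma$ have modulus one.
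\end{proposition}

Write $V=\Cb e_+\oplus W\oplus\Cb e_-$, where $\gamma e_+=\lambda e_+$, $\gamma e_-=\mu e_-$, and $\gamma W=W$. Consider the transverse flags
\[
a=(\Cb e_+\subset\Cb e_+\oplus W),\qquad b=(\Cb e_-\subset W\oplus\Cb e_-).
\]
The points $x_a$ and $x_b$ lie in $K$, since they are the limits of $\gamma^{\pm k}y$ for generic $y\in\Omega$. In particular $\ell_0(e_\pm)\ne0$. So the hyperplanes $\gamma^k\ker\ell_0$ converge to $\xi_a$ as $k\to\infty$ and to $\xi_b$ as $k\to-\infty$. These hyperplanes belong to $\Cc(K)$ and miss the open set $\Omega$, and both properties pass to the limit. Thus $a$ and $b$ are adapted to $K$, and $\Omega$ misses $\xi_a$ and $\xi_b$.

The coordinates given by $(a,b)$ assign to $(w,z)\in W\times\Cb$ the point $[e_++w+ze_-]$. In them
\[
\gamma(w,z)=\big(Aw,(\mu/\lambda)z\big),\qquad\text{where }A=\lambda^{-1}\gamma|_W.
\]
By Proposition~\ref{prop:cone}, the projection of $\Omega$ to the $z$-axis is the interior of $C_b$. It does not contain $0$, since $\Omega$ misses $\xi_a$. So $C_b\subset\Cb$ is a closed sector of angle at most $\pi$. This sector is invariant under multiplication by $\mu/\lambda$, and therefore
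\begin{equation}\label{eq:positive}
\mu/\lambda\in\Rb_{>0}.
\end{equation}
After rescaling $e_-$ we may assume that
\[
\Rb_{\ge0}\subset C_b\subset\{\Imag z\ge0\}.
\]

Now fix $g\in\Gamma_0$ and put $\ell=\ell_0\circ g$. Then $K$ is contained in the chart $\{\ell\ne0\}$ and is convex there. The point $(0,1)$ lies in $K$, so we may rescale $\ell$ to have $\ell(e_++e_-)=1$. Let $\varphi=\ell|_W$ and $\kappa=\ell(e_-)$.

\begin{lemma}\label{lem:paraboloid}
There is a constant $c_0$ such that
\[
(\Imag\varphi(w))^2\le c_0\abs z
\]
for all $(w,z)\in K$ close enough to the origin.
\end{lemma}

\begin{proof}
Let $(w,z)\in K$ and $s\in[-1,1]$. Since $1+s\in C_b$, the point $(w,z+1+s)$ lies in $K$. The value of $\ell$ on its lift $e_++w+(z+1+s)e_-$ is
\[
\delta=1+\varphi(w)+\kappa(z+s),
\]
and $\delta\ne0$. The segment from $(0,1)$ to this point in the chart $\{\ell\ne0\}$ lies in $K$. It consists of the classes of the vectors
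\[
(1-t)(e_++e_-)+t\delta^{-1}\big(e_++w+(z+1+s)e_-\big),\qquad 0\le t\le1.
\]
For small $t$, the second coordinate of such a point is $1+t(z+s)/\delta+O(t^2)$. By Proposition~\ref{prop:cone}(2) this number lies in $C_b$, so its imaginary part is nonnegative. Hence $\Imag\big((z+s)\overline\delta\,\big)\ge0$. Expanding, we get
\[
s\Imag\varphi(w)\le\Imag z+\Imag\big(z\overline{\varphi(w)}\big)-\abs{z+s}^2\Imag\kappa.
\]
Put $c=\max\{1,\abs\kappa\}$. When $(w,z)$ is close to the origin, the right-hand side is at most $3\abs z+2cs^2$, and we may take $s=\Imag\varphi(w)/(4c)$. This gives $(\Imag\varphi(w))^2\le24c\abs z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:eigenvalues}]
Fix a closed ball $B\subset\Omega$ in the coordinates $(w,z)$. The sets $\gamma^kB$ lie in $K$ and converge to the origin. So by Lemma~\ref{lem:paraboloid},
\[
\abs{\Imag\varphi(A^kw)}=O\big(\abs{\mu/\lambda}^{k/2}\big)
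\]
uniformly for $(w,z)\in B$. A complex linear functional has the same norm as its imaginary part, and so $\norm{\varphi\circ A^k}=O(\abs{\mu/\lambda}^{k/2})$.

As $g$ varies in $\Gamma_0$, the functionals $\ell$ span $V^*$, and thus the functionals $\varphi$ span $W^*$. Therefore $\norm{A^k}=O(\abs{\mu/\lambda}^{k/2})$. It follows that every eigenvalue $\nu$ of $\gamma|_W$ satisfies $\abs\nu^2\le\abs{\lambda\mu}$.

The same argument applied to $\gamma^{-1}$ gives the opposite inequality, so $\abs\nu^2=\abs{\lambda\mu}$. Since $\det\gamma=1$, we obtain $\abs{\lambda\mu}=1$ and $\abs\nu=1$. Finally, $\lambda\overline\mu$ is a positive real number by \eqref{eq:positive}, so it equals $1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:complex}}

We first recover a matrix coefficient from the extreme eigenvalues by a standard limiting argument.

\begin{lemma}\label{lem:form}
The group $\Gamma_0$ preserves a nondegenerate Hermitian form $J$, which is unique up to a real scalar.
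\end{lemma}

\begin{proof}
By Proposition~\ref{prop:biproximal} there is a biproximal $\gamma\in\Gamma_0$. Let $\lambda,\mu$ be its extreme eigenvalues, and define the rank one projections
\[
\pi_+=\lim_{k\to\infty}\lambda^{-k}\gamma^k,\qquad \pi_-=\lim_{k\to\infty}\mu^k\gamma^{-k}.
\]
Suppose $g\in\Gamma_0$ satisfies $\tr(\pi_+g)\ne0$ and $\tr(\pi_-g^{-1})\ne0$. Then $\gamma^kg$ is biproximal for large $k$. Its top eigenvalue is asymptotic to $\lambda^k\tr(\pi_+g)$, and the top eigenvalue of its inverse is asymptotic to $\mu^{-k}\tr(\pi_-g^{-1})$. By Proposition~\ref{prop:eigenvalues}, these two eigenvalues are complex conjugates, and so are $\lambda$ and $\mu^{-1}$. Hence
\[
\tr(\pi_+g)=\overline{\tr(\pi_-g^{-1})}=\tr\big(\pi_-^*(g^{-1})^*\big),
\]
where $*$ denotes the conjugate transpose. This identity holds on a nonempty Zariski open subset of $\Gamma_0$, so it holds on all of $\Gamma_0$.

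Thus the irreducible representations $g\mapsto g$ and $g\mapsto(g^{-1})^*$ have a nonzero matrix coefficient in common, and so they are isomorphic. In other words, there is an invertible matrix $J$ with $g^*Jg=J$ for all $g\in\Gamma_0$. By Schur's lemma $J$ is unique up to a complex scalar. In particular $J^*$ is a multiple of $J$, so we can rescale $J$ to be Hermitian.
\end{proof}

\begin{lemma}\label{lem:signature}
Up to sign, $J$ has signature $(n,1)$.
\end{lemma}

\begin{proof}
Let $\mf g_0$ be the Lie algebra of $G_0$, which acts irreducibly on $V$. By a theorem of Mostow~\cite{Mos}, some Cartan involution of the unitary group of $J$ restricts to a Cartan involution of $G_0$. So there are a $J$-orthogonal splitting $V=V_+\oplus V_-$ into a positive and a negative definite subspace, and a Cartan decomposition $\mf g_0=\mf k_0\oplus\mf p_0$, such that $\mf k_0$ preserves $V_\pm$ and each element of $\mf p_0$ has the form
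\[
\begin{pmatrix}0&R^*\\R&0\end{pmatrix},\qquad R:V_+\to V_-.
\]

Let $\mf a_0\subset\mf p_0$ be a Cartan subspace. Since $G_0$ contains a biproximal element, $\mf a_0\ne0$ and the highest and lowest restricted weight spaces of $V$ are complex lines. So every loxodromic element of $\Gamma_0$ is biproximal. By Proposition~\ref{prop:eigenvalues}, all other restricted weights vanish on the Jordan projections of these elements. By Theorem~\ref{thm:benoist}(3), these weights vanish identically. Hence each element of $\mf a_0$ has rank at most two. Every element of $\mf p_0$ is conjugate into $\mf a_0$, so all the maps $R$ have rank at most one.

If the sum of two rank one maps has rank at most one, then they have the same image or the same kernel. It follows that the nonzero maps $R$ either all have the same image or all have the same kernel. In the second case the maps $R^*$ all have the same image. So, after changing the sign of $J$ if necessary, the images of the maps $R$ span a line $V_1\subset V_-$. This line is $\mf k_0$-invariant because $[\mf k_0,\mf p_0]\subset\mf p_0$. Then $V_+\oplus V_1$ is $\mf g_0$-invariant, and irreducibility gives $V_-=V_1$.
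\end{proof}

The group $\widetilde\Gamma$ normalizes $\Gamma_0$. So by Lemma~\ref{lem:form}, each of its elements multiplies $J$ by a nonzero real number. Since $n\ge2$, the forms $J$ and $-J$ have different signatures by Lemma~\ref{lem:signature}, and so this number is positive. Therefore $\Gamma$ is conjugate to a subgroup of $\PU(n,1)$, which completes the proof of Theorem~\ref{thm:complex}. \qed

\end{document}
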